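\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\MA}{\mathcal M}
\newcommand{\Sol}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\Rs}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Liouville theorem for convex functions\\
with aperiodic Monge--Amp\`ere measure}
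\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the entire convex Alexandrov solutions of
\[
 \det D^2u=\mu\quad\text{in }\R^n
\]
when the measure $\mu$ is weakly close to Lebesgue measure on large centered ellipsoids. No periodicity or regularity is assumed, and all nonnegative almost periodic densities of mean one are included. Modulo affine functions, the solutions form a space homeomorphic to $\R^{n(n+1)/2-1}$, as in the J\"orgens--Calabi--Pogorelov theorem. Under a logarithmic rate of equidistribution, they correspond bijectively to their asymptotic Hessians. This determines all locally optimal allocations of Lebesgue measure to a Poisson process, also in the plane, where the transport cost is infinite. For an arbitrary stationary ergodic random measure, we prove existence and uniqueness of the solution whose Hessian is stationary with prescribed mean.
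\end{abstract}

\section{Introduction and main results}

\subsection{Entire solutions and earlier classifications}

By the work of J\"orgens, Calabi and Pogorelov~\cite{Jorgens,Calabi,Pogorelov}, the convex solutions of $\det D^2u=1$ on $\R^n$ are the convex quadratic polynomials with unimodular Hessian. Modulo affine functions, they form a manifold of dimension $n(n+1)/2-1$. We ask for which right-hand sides this description survives.

Two classes of data have been understood. The first consists of decaying perturbations of a constant. Caffarelli and Li~\cite{CL2003} treated densities equal to one outside a compact set, and Bao, Li and Zhang~\cite{BLZ} allowed perturbations that decay at a power rate together with their derivatives. The second class consists of periodic data. For positive H\"older continuous periodic densities, Caffarelli and Li~\cite{CL2004} showed that each solution differs from a quadratic polynomial by a periodic function. Li and Lu~\cite{LiLu} removed the continuity assumption, and Teixeira and Zhang~\cite{TZ} added decaying perturbations. Jin, Li, Tran and Tu~\cite{JLT} reached all nonzero periodic measures. Hu and Tu~\cite{HuTu} have just proved a counterpart for the complex equation under two-sided quadratic growth.

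Beyond these classes, Chou and Wang~\cite{ChouWang} constructed infinitely many entire solutions for every density between two positive constants, and Jian and Wang~\cite{JianWang} extended this to doubling measures. These results do not describe all solutions. To our knowledge, no classification was known for almost periodic or random data.

The random case is a question about optimal transport in infinite volume. Huesmann and Sturm~\cite{HS} proved that there is a unique optimal equivariant allocation of Lebesgue measure to a Poisson process whenever the cost per unit volume is finite. Huesmann~\cite{Huesmann} extended this to other random measures. For the quadratic cost in the plane, the finiteness assumption fails~\cite{AKT}. Goldman, Huesmann and Otto~\cite{GHO18} nevertheless obtained a locally optimal allocation, as a subsequential limit in law of recentered optimal maps on large tori; see also~\cite{GHO21}. Their construction leaves undecided whether the limit is unique, whether it is determined by the points, and which other locally optimal allocations exist. We answer these questions as well.

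\subsection{Main results}

Let $n\ge2$, and let $\mu$ be a nonnegative locally finite Borel measure on $\R^n$. For a convex function $u$, write $\MA(u)(G)=|\partial u(G)|$. We denote by $\Sol(\mu)$ the space of convex solutions of
\begin{equation}\label{eq:MA}
 \MA(u)=\mu\quad\text{in }\R^n,
\end{equation}
taken modulo affine functions, with the topology of locally uniform convergence. Let $\A$ be the set of positive definite symmetric matrices of determinant one, and put $Q_A(x)=\frac12x\cdot Ax$ and $Q=Q_I$.

An \emph{ellipsoid} always means a set $E=TB_1$, where $B_r$ is the open ball of radius $r$ about the origin and $T$ is an invertible matrix. Define
\[
 \disc(\mu,E)=\sup_\phi\frac1{|\det T|}\left|\int\phi(T^{-1}x)\,(d\mu-dx)\right|,
 \qquad
 \delta_\mu(R)=\sup_{E\supset B_R}\disc(\mu,E),
\]
where $\phi$ ranges over the $1$-Lipschitz functions that vanish outside $B_1$.

Solutions need not be asymptotic to any quadratic polynomial, so we label them at a finite scale. We call $u$ \emph{balanced on $E$} if the matrix $\int_Eu\,x\otimes x\,dx$ is a scalar multiple of $\int_Ex\otimes x\,dx$. Adding an affine function does not affect this property. The form $Q_A$ is balanced on $E$ exactly when $E$ is one of its sublevel sets.

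\begin{theorem}\label{thm:main}
There is $\delta_0=\delta_0(n)>0$ with the following property. Suppose that $\delta_\mu(R_0)\le\delta_0$ for some $R_0>0$. Then:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item for each ellipsoid $E\supset B_{R_0}$, exactly one element of $\Sol(\mu)$ is balanced on $E$;
\item every element of $\Sol(\mu)$ arises in this way;
\item $\Sol(\mu)$ is homeomorphic to $\R^{n(n+1)/2-1}$.
\end{enumerate}
\end{theorem}

No growth condition is imposed on the solutions. A mild rate of equidistribution allows us to move the label to infinity.

\begin{theorem}\label{thm:rate}
There is $p=p(n)$ such that, if $\delta_\mu(R)=O((\log R)^{-p})$ as $R\to\infty$, then every convex solution of~\eqref{eq:MA} satisfies
\begin{equation}\label{eq:asymptotic}
 u(x)=Q_A(x)+o(|x|^2)\qquad(|x|\to\infty)
\end{equation}
for some $A\in\A$. The map $u\mapsto A$ is a homeomorphism from $\Sol(\mu)$ onto $\A$.
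\end{theorem}

Section~\ref{sec:prelim} gives two planar examples. The first shows that Theorem~\ref{thm:main}(i) fails for general densities between two positive constants. The second shows that Theorem~\ref{thm:rate} fails with $p=1$. We do not determine the best value of $p$.

\begin{corollary}\label{cor:classes}
Put $\omega(r)=\sup_x\bigl|r^{-n}\mu(x+[0,r)^n)-1\bigr|$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item Theorem~\ref{thm:main} applies if $\omega(r)\to0$, and in particular to every nonnegative Bohr almost periodic density of mean one. It also applies to every measurable density with $|f-1|\le\delta_0/|B_1|$.
\item Theorem~\ref{thm:rate} applies if $\omega(r)=O((\log r)^{-p})$. This includes periodic measures and H\"older continuous quasiperiodic densities with Diophantine frequencies, both of mean one. It also includes bounded measurable densities $f=1+O((\log|x|)^{-p})$.
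\end{enumerate}
\end{corollary}

\begin{proof}
A test function for an ellipsoid $E\supset B_R$ is bounded by one and is $R^{-1}$-Lipschitz. Tiling space by cubes of side $\sqrt R$ gives $\delta_\mu(R)\le C(\omega(\sqrt R)+R^{-1/2})$ for large $R$. The averages of an almost periodic function converge uniformly in the center. In the quasiperiodic case $f(x)=F(\Xi x)$, with $F$ H\"older continuous on a torus and $|\Xi^\top k|\ge c|k|^{-\tau}$ for integer vectors $k\ne0$. Approximating $F$ by its Fej\'er means gives a power rate for $\omega$. The remaining cases are immediate.
\end{proof}

An \emph{allocation} to $\mu$ is a Borel map $\tau:\R^n\to\R^n$ that pushes Lebesgue measure forward to $\mu$; maps that agree almost everywhere are identified. It is \emph{locally optimal} for the quadratic cost if its graph is cyclically monotone off a null set.

\begin{corollary}\label{cor:poisson}
Let $\mu$ be a Poisson process of intensity one in $\R^n$. Almost surely, Theorem~\ref{thm:rate} applies, and every locally optimal allocation satisfies $\tau(y)=A^{-1}y+o(|y|)$ for some $A\in\A$. Each $A$ occurs for exactly one such allocation, up to a translation of the variable $y$.
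\end{corollary}

\begin{proof}
Appendix~\ref{app:poisson} shows that $\delta_\mu(R)=O(R^{-1/4})$ almost surely. By Rockafellar's theorem, a locally optimal allocation is the gradient of a finite convex function $\psi$. The Legendre transform $u=\psi^*$ is finite at every point of the process, hence on $\R^n$, and it solves~\eqref{eq:MA}. Conversely, a solution satisfies~\eqref{eq:asymptotic}, so $u^*$ is finite and $\nabla u^*$ is a locally optimal allocation. By convexity, \eqref{eq:asymptotic} gives $\nabla u^*(y)=A^{-1}y+o(|y|)$. Adding a linear function to $u$ translates $y$.
\end{proof}

Finally, let $\mu$ be any stationary ergodic random measure of intensity one. A \emph{stationary solution} is a random element $u$ of $\Sol(\mu)$, possibly defined on a larger probability space, such that the law of $(\mu,u)$ is translation invariant. To define finite-volume approximations, let $\xi$ be uniform on $[0,1)^n$ and independent of $\mu$. Restrict $\mu$ to the cube $L([0,1)^n-\xi)$, extend periodically, and normalize the mean density to one. Call the result $\mu_L$, with $\mu_L=dx$ if the cube carries no mass. By~\cite{Cordero} (see also~\cite[Theorem~1.2]{JLT}), there is a convex $u_L$, unique up to a constant, such that $\MA(u_L)=\mu_L$ and $u_L-Q$ is periodic. The map $\nabla u_L^*$ is the optimal map on the torus.

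\begin{theorem}\label{thm:stationary}
For each $A\in\A$ there is a stationary solution with $\EE D^2u=A\,dx$. It is almost surely unique, it is a measurable function of $\mu$, and it satisfies~\eqref{eq:asymptotic}. For $A=I$, it is the limit in probability of $u_L$, modulo affine functions, as $L\to\infty$.
\end{theorem}

No mixing or finite-cost assumption is needed here. In this generality we make no claim about nonstationary solutions. For the Poisson process, $\xi$ may be replaced by the center of the unit cube. Thus the recentered torus maps converge without passing to a subsequence, and their limit is the allocation of Corollary~\ref{cor:poisson} with $A=I$.

\subsection{Outline of the proof}

The key idea comes from Hu and Tu~\cite[Section~6]{HuTu}. If two functions have the same Monge--Amp\`ere measure and are both close to a quadratic polynomial, then their difference obeys a low-point estimate, and hence an oscillation inequality. The constants depend neither on the size of the difference nor on the fine structure of the measure. This builds on the large-scale Harnack theory of~\cite{JLT} and on the critical density estimate of Caffarelli and Guti\'errez~\cite{CG}. In~\cite{HuTu,JLT}, such estimates compare a solution with a periodic corrector or with its own translates. We have neither, so we use the estimate to linearize the equation at an arbitrary solution.

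In Section~\ref{sec:homog}, a homogenization estimate shows that every solution is nearly quadratic on a sequence of growing ellipsoids. Their shapes change slowly but need not converge. In Section~\ref{sec:difference}, we combine the low-point estimate with the divergence structure of the cofactor matrix. If two solutions are $\eta$-close to $Q$, we find that their difference is harmonic up to a \emph{relative} error $C\eta^\gamma$.

In Section~\ref{sec:rigidity}, we show that this harmonic function must be quadratic. A term of higher degree would grow from one scale to the next, until one of the two solutions could no longer be nearly quadratic. This step is in the spirit of the compactness method of Avellaneda and Lin~\cite{AL} and of Simon's three-annulus argument~\cite{Simon}. It gives uniqueness. Existence follows from a degree argument over ellipsoids, as in~\cite{ChouWang,JianWang}. In Section~\ref{sec:stationary}, two stationary solutions with the same mean Hessian are seen to span a segment of solutions, which the linearization and a mixed energy estimate rule out.

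\section{Preliminaries and two examples}\label{sec:prelim}

Constants $c,C>0$ depend only on $n$ unless otherwise indicated. For a matrix $M$, we write $\|M\|$ for the operator norm, $|M|$ for the Euclidean norm, and $M^\circ$ for the traceless part. The map $A\mapsto A^\circ$ is a diffeomorphism from $\A$ onto the traceless symmetric matrices. We fix a standard mollifier $\rho_s$ supported in $B_s$, and set
\[
 [w]_r=\min_{\ell\text{ affine}}\ \sup_{B_r}|w-\ell|.
\]
Convergence modulo affine functions means convergence in all these seminorms. Comparing the minimizers on consecutive dyadic balls shows that $[w]_r=o(r^2)$ implies $w=o(|x|^2)$. Likewise, a bound $[w]_r\le Cr^2$ for $r\ge1$ implies $|w-\ell|\le C'(1+|x|^2)$ for some affine $\ell$.

For an invertible matrix $T$, define
\[
 \Rs_Tu(x)=|\det T|^{-2/n}u(Tx),\qquad
 \Rs_T\mu(G)=|\det T|^{-1}\mu(TG),\qquad \Rs_r=\Rs_{rI}.
\]
Then $\MA(\Rs_Tu)=\Rs_T\MA(u)$, and
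\begin{equation}\label{eq:delta-scaling}
 \delta_{\Rs_T\mu}(1)\le\delta_\mu(R)\qquad\text{if }TB_1\supset B_R.
\end{equation}
We use~\eqref{eq:delta-scaling} without comment whenever we rescale a solution.

Let $\varphi=c_n(1-|x|^2)_+^2$, with $c_n$ chosen so that $\int\varphi\,dx=1$. The averaged Hessian
\[
 H(w)=\int w\,D^2\varphi\,dx
\]
satisfies $|H(w)|\le C[w]_1$. If $w$ is a quadratic polynomial, or is bounded and harmonic in $B_1$, then $H(w)=D^2w(0)$. Since $(D^2\varphi)^\circ=8c_n(x\otimes x)^\circ$ in $B_1$, a function $u$ is balanced on $TB_1$ exactly when $H(\Rs_Tu)^\circ=0$. If $u$ is convex and $u\ge0=u(0)$, then $x\cdot\nabla u\ge u$, and so
\begin{equation}\label{eq:trace}
 \tr H(u)=4c_n\int_{B_1}(1-|x|^2)\,x\cdot\nabla u\,dx\ge c\sup_{B_{1/2}}u.
\end{equation}
Convexity also gives, for $0<\eta\le1$,
\begin{equation}\label{eq:gradient}
 |u-Q|\le\eta\ \text{ on }B_1(x)
 \quad\Longrightarrow\quad
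 |y-x|\le3\sqrt\eta\ \text{ for all }y\in\partial u(x).
\end{equation}

We use the following classical facts about convex functions; see~\cite{Figalli,Gutierrez}.
\begin{enumerate}[label=\textup{(M\arabic*)},itemsep=1pt]
\item Locally uniform convergence implies vague convergence of the Monge--Amp\`ere measures.
\item If $G=\{a>b\}$ is relatively compact in the common domain of $a$ and $b$, then $\MA(a)(G)\le\MA(b)(G)$.
\item If $u$ vanishes on the boundary of a bounded convex domain $\Omega$, then
$|u(x)|^n\le C(\operatorname{diam}\Omega)^{n-1}\dist(x,\partial\Omega)\,\MA(u)(\Omega)$.
\item The Dirichlet problem for a finite measure has a unique solution, for constant boundary data on a bounded convex domain and for continuous data on a ball. The solutions converge locally uniformly when the domains converge, the boundary data converge uniformly, and the measures converge vaguely with bounded masses.
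\item If $\Omega$ is convex, $B_1\subset\Omega\subset B_K$, $\MA(v)=dx$ in $\Omega$, and $v$ is constant on $\partial\Omega$, then $v$ is smooth, with $C_K^{-1}I\le D^2v\le C_KI$ and $|D^3v|\le C_K$ on $B_{1/2}$.
\end{enumerate}

\begin{lemma}\label{lem:smooth}
Let $U,V$ be convex solutions of~\eqref{eq:MA}. On every closed ball, they are uniform limits of smooth uniformly convex functions $U_\varepsilon,V_\varepsilon$ with $\det D^2U_\varepsilon=\det D^2V_\varepsilon$. Moreover, $\MA((1-t)U+tV)\ge\mu$ for $0\le t\le1$.
\end{lemma}

\begin{proof}
On a larger ball, solve the Dirichlet problems with density $\mu*\rho_\varepsilon+\varepsilon$ and boundary values $U*\rho_\varepsilon$ and $V*\rho_\varepsilon$. The solutions are smooth by~\cite{CNS} and converge by (M4). The last assertion follows from the concavity of $\det^{1/n}$ and (M1).
\end{proof}

\begin{example}
Let $n=2$ and $0<\varepsilon<1/24$. Choose a smooth positive function $a$ on $\R$ that equals one on $(-\infty,0]$ and is periodic on $[0,\infty)$, with period $1/\varepsilon$ and mean one. We require $a\le\varepsilon$ on an interval of length $1/\varepsilon-1$ in each period. Let $y$ solve
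\[
 y'=y-y^2+a(9-y),\qquad y=3\ \text{ on }(-\infty,0].
\]
Then $1\le y\le9$, and $(y-1)'\le-(y-1)+8\varepsilon$ where $a\le\varepsilon$. Hence the mean of $y$ over each period is at most $1+24\varepsilon$. In polar coordinates, define $z(r)$ and $w=\phi(r)\cos3\theta$ by $z=r^2/2$ and $\phi=r^3$ for $r\le1$, and
\[
 rz''/z'=a(\log r),\qquad r\phi'/\phi=y(\log r).
\]
The eigenvalues of $D^2z$ lie between two positive constants. Also $\phi=O(r^{1+24\varepsilon})$, so $D^2w$ is bounded. The equation for $y$ says precisely that $\cof(D^2z):D^2w=0$. For small $t>0$, the functions $z\pm tw$ are therefore uniformly convex and have the same Hessian determinant $\det D^2z+t^2\det D^2w$, which lies between two positive constants. Both are balanced on every disc $B_r$.
\end{example}

\begin{example}
Let $b=\varepsilon\sin\log\log(e+|x|^2)$ and $u=\frac12(e^bx_1^2+e^{-b}x_2^2)$ on $\R^2$. Then $D^2u=\operatorname{diag}(e^b,e^{-b})+O(\varepsilon/\log(e+|x|^2))$. For small $\varepsilon>0$, the function $u$ is convex and $\delta_{\MA(u)}(R)=O(1/\log R)$, but~\eqref{eq:asymptotic} holds for no $A$.
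\end{example}

\section{Homogenization and balanced ellipsoids}\label{sec:homog}

We begin with Caffarelli's estimates for sections (see~\cite{Figalli,Gutierrez}), which remain valid at large scales under our hypothesis.

\begin{lemma}\label{lem:sections}
There is $\delta_1\in(0,1)$ such that the following holds if $\delta_\mu(1)\le\delta_1$. Let $u$ be convex on an open convex set $\Omega$, with $\MA(u)=\mu$ there and $u\ge0=u(0)$. Put $S_t=\{u<t\}$, and assume that $B_1\subset S_h$ and $\overline{S_{2h}}\subset\Omega$. Then $m=\sup_{B_1}u$ is positive, and:
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item for $m\le t\le h$, there is an ellipsoid $E$ with $S_t+E\subset S_{2t}\subset CE$ and $ct^{n/2}\le|E|\le Ct^{n/2}$;
\item for $m\le t\le h$, the set $S_t$ contains $B_r$ with $r=\frac14(t/m)^c$;
\item if $u$ is balanced on $B_1$, then $m\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
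Let $S\supset B_{1/2}$ be a bounded open convex set. John's lemma gives a point $x_0$ and an ellipsoid $F$ with $x_0+F\subset S\subset x_0+nF$. By symmetry, $B_{1/2}\subset nF$ and $S\subset2nF$. Thus $\disc(\mu,4nF)\le\delta_1$. For small $\delta_1$, testing with two tent functions gives
\begin{equation}\label{eq:mass}
 \mu(S)\le C|F|,\qquad \mu(x_0+\tfrac12F)\ge c|F|.
\end{equation}
In particular $\mu(B_{1/2})>0$, so $m'=\sup_{B_{1/2}}u$ is positive.

Let $m'\le t\le h$. By convexity, $S_t\supset B_{1/2}$. If $S\subset S_{2t}$, then $\partial u(x_0+\frac12F)$ lies in $4t$ times the polar body of $F$. With~\eqref{eq:mass}, this gives $|F|^2\le Ct^n$. Exhausting $S_{2t}$ by such sets shows that it has finite volume, hence is bounded. Now take $S=S_{2t}$ and apply (M3) to $u-2t$, in coordinates in which $F$ is the unit ball. A point of $S_t$ at distance $d$ from $\partial S_{2t}$ in these coordinates satisfies $t^n\le Cd|F|^2$. It follows that $|F|\ge ct^{n/2}$ and $d\ge c$. This proves (a), with $E=cF$, in the larger range $m'\le t\le h$.

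By (a), $(1+C^{-1})S_t\subset S_{2t}$. Iteration gives $S_t\supset B_r$ with $r=\frac14(t/m')^c$, which implies (b). Since $S_m$ does not contain $\overline{B_1}$, it also gives $m\le Cm'$.

For (c), use (a) with $t=m$. The ellipsoid $E$ has a semiaxis of length at least $c\sqrt m$, in some direction $e$. Since $0\le u\le2m$ on $B_1+E$, we have $|\partial_eu|\le C\sqrt m$ on $B_1$, and hence $e\cdot H(u)e\le C\sqrt m$. If $H(u)$ is scalar, then~\eqref{eq:trace} gives $m\le Cm'\le C\sqrt m$.
\end{proof}

For an entire solution, the lemma applies for every $h\ge m$ once we subtract a supporting function at the origin. We then have $m\le4[u]_1$, so (b) gives
\begin{equation}\label{eq:growth}
 [u]_r\le Cr^C[u]_1\qquad\text{for }r\ge1,\ u\in\Sol(\mu),\ \delta_\mu(1)\le\delta_1.
\end{equation}

The next estimate is crude but sufficient. Much better rates are known under additional assumptions~\cite{JLT2,CGLWZ}.

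\begin{lemma}\label{lem:homog}
Let $\Omega$ be convex with $B_1\subset\Omega\subset B_K$, and let $\disc(\mu,B_{2K})\le\delta$, where $0<\delta<1$. If $u,v$ are convex, vanish on $\partial\Omega$, and satisfy $\MA(u)=\mu$ and $\MA(v)=dx$ in $\Omega$, then
\[
 |u-v|\le C_K\delta^\kappa,\qquad \kappa=(n^2+2n+2)^{-1}.
\]
\end{lemma}

\begin{proof}
In this proof constants depend on $K$. We have $\mu(\Omega)\le C$, so (M3) bounds $|u|$ and $|v|$ by $C\dist(\cdot,\partial\Omega)^{1/n}$. Put $t=\delta^\kappa$ and $g=((1+t)v-u-t)_+$, extended by zero. Where $g>0$ we have $u<-t$, so the distance to $\partial\Omega$ is at least $ct^n$. By convexity, $g$ is $Ct^{-n}$-Lipschitz. Apply (M2) to the sets $\{g>s\}$ and integrate in $s>0$ to get
\[
 (1+t)^n\int g\,dx\le\int g\,d\mu\le\int g\,dx+C\delta t^{-n}.
\]
Therefore $ct^{n^2}(\max g)^{n+1}\le\int g\,dx\le C\delta t^{-n-1}$. This gives $\max g\le Ct$, and so $v-u\le Ct$. For the opposite bound, argue in the same way with $g=(u-(1-t)v-t)_+$, which satisfies $\int g\,d\mu\le(1-t)^n\int g\,dx$.
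\end{proof}

\begin{proposition}\label{prop:flat}
There is $\gamma=\gamma(n)>0$ with the following property. Let $\delta_\mu(1)\le\delta$, where $0<\delta\le\delta_1$, and let $u\in\Sol(\mu)$ satisfy $[u]_1\le M$. Then there is $A\in\A$ such that
\[
 \|A\|\le C_M,\qquad [u-Q_A]_r\le C_{M,r}\,\delta^\gamma\quad\text{for all }r\ge1.
\]
If $u\in\Sol(\mu)$ is balanced on $B_1$, then $[u-Q]_r\le C_r\delta^\gamma$ for all $r\ge1$.
\end{proposition}

\begin{proof}
Normalize $u\ge0=u(0)$. Put $\gamma=\kappa/3$ and $h=\delta^{-2\gamma}$. We may assume $h\ge4M$, since otherwise the claim follows from~\eqref{eq:growth} with $A=I$. Let $E=TB_1$ be given by Lemma~\ref{lem:sections}(a) with $t=h$. Let $v$ solve $\MA(v)=dx$ in $S_{2h}$, with $v=2h$ on the boundary. Since $CE\supset B_1$, we may apply Lemma~\ref{lem:homog} and (M5) after rescaling by $T$. We obtain $|u-v|\le Ch\delta^\kappa=C\delta^\gamma$ and, for $x\in\frac12E$ and $\zeta\in\R^n$,
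\[
 ch|T^{-1}\zeta|^2\le\zeta\cdot D^2v(x)\zeta\le Ch|T^{-1}\zeta|^2,
 \qquad |v(x)-P(x)|\le Ch|T^{-1}x|^3.
\]
Here $P$ is the quadratic Taylor polynomial of $v$ at the origin.

Let $\lambda$ be the length of the shortest semiaxis of $E$, so that $\lambda\ge c$. Choose $x\in B_1\cap\frac12E$ on that axis with $|x|\ge c$. Then
\[
 ch\lambda^{-2}\le v(x)+v(-x)-2v(0)\le4M+C.
\]
Thus $\lambda\ge c_M\sqrt h=c_M\delta^{-\gamma}$, and $A=D^2v(0)$ satisfies $\|A\|\le C_M$. For $1\le r\le\lambda/2$ we get $[u-Q_A]_r\le C_Mr^3\delta^\gamma$. For $r>\lambda/2$ we have $\delta^\gamma\ge c_M/r$, and~\eqref{eq:growth} applies.

If $u$ is balanced, Lemma~\ref{lem:sections}(c) allows $M=C$. Then $|A^\circ|=|H(u-Q_A)^\circ|\le C\delta^\gamma$, and hence $|A-I|\le C\delta^\gamma$.
\end{proof}

\begin{lemma}\label{lem:balance}
For each $K\ge2$ there is $\eta>0$ with the following property. If $u$ is convex and $[u-Q]_{K+1}\le\eta$, then there is exactly one $A\in\A$ such that $A^{-1/2}B_1\subset B_K$ and $u$ is balanced on $A^{-1/2}B_1$. Moreover, $|A-I|\le C|H(u)^\circ|$.
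\end{lemma}

\begin{proof}
Use $X=(A^{-1})^\circ$ as a coordinate on $\A$. The condition $A^{-1/2}B_1\subset B_K$ defines a compact neighborhood of $X=0$. The function $u$ is balanced on $A^{-1/2}B_1$ exactly when
\[
 X+G(X)=0,\qquad\text{where }G(X)=H\bigl((u-Q)\circ A^{-1/2}\bigr)^\circ.
\]
On this neighborhood $|G|\le C\eta$, and $G$ is $C_K\sqrt\eta$-Lipschitz by~\eqref{eq:gradient}. For small $\eta$, the map $X\mapsto X+G(X)$ is therefore injective, and $-G$ is a $\frac12$-contraction of a fixed small ball about zero. Its fixed point satisfies $|X|\le2|G(0)|=2|H(u)^\circ|$.
\end{proof}

\begin{lemma}\label{lem:chain}
There is $\delta_2\in(0,\delta_1]$ such that the following holds if $\delta_\mu(R_0)\le\delta_2$ and $u\in\Sol(\mu)$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item The function $u$ is balanced on some ellipsoid containing $\overline{B_{R_0}}$.
\item Suppose that $u$ is balanced on $TB_1\supset B_R$, where $R\ge R_0$, and let $2\le s\le4$. Then $u$ is balanced on $sTA^{-1/2}B_1$ for some $A\in\A$ with $|A-I|\le C\delta_\mu(R)^\gamma$. This ellipsoid contains $\frac32TB_1$.
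\item Among the ellipsoids of a given volume that contain $B_{R_0}$, there is at most one on which $u$ is balanced.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $R_0=1$ and $u\ge0=u(0)$.

(a) The ellipsoids $E=TB_1$ of Lemma~\ref{lem:sections}(a) satisfy $[\Rs_Tu]_1\le C$, and their inradii tend to infinity with $t$. Proposition~\ref{prop:flat} gives $A\in\A$ with $\|A\|\le C$ and $[\Rs_{TA^{-1/2}}u-Q]_3\le C\delta_2^\gamma$. By Lemma~\ref{lem:balance} with $K=2$, the function $u$ is balanced on an ellipsoid containing $cE$.

(b) Proposition~\ref{prop:flat} gives $[\Rs_{sT}u-Q]_3\le C\delta_\mu(R)^\gamma$. Apply Lemma~\ref{lem:balance} with $K=2$.

(c) Rescale so that one of two such ellipsoids is $B_1$, and call the other $E$. Lemma~\ref{lem:sections}(c), applied to each of them, gives $u\le C$ on $B_1\cup E$. By Lemma~\ref{lem:sections}(a), the convex hull of $B_1\cup E$ has volume at most $C$. Thus $E\subset B_K$ with $K=K(n)$. Proposition~\ref{prop:flat} and Lemma~\ref{lem:balance} now give $E=B_1$.
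\end{proof}

\section{The difference of two solutions}\label{sec:difference}

The following low-point estimate is a real version of the one in~\cite[Section~6]{HuTu}. Only the closeness of the potential to $Q$ enters the hypotheses.

\begin{lemma}\label{lem:lowpoint}
There is $\eta_1\in(0,1)$ such that the following holds. Let $U$ and $f$ be smooth on $\overline{B_4}$, with $D^2U>0$ and
\[
 [U-Q]_4\le\eta_1,\qquad f\ge0,\qquad
 \tr\bigl((D^2U)^{-1}D^2f\bigr)\le0,\qquad \min_{\overline{B_1}}f\le\eta_1.
\]
Then $\MA(U)(B_1\cap\{f\le3\})>\frac12\MA(U)(B_1)$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for pairs $U_k,f_k$ that satisfy the hypotheses with $1/k$ in place of $\eta_1$. After subtracting affine functions, $|U_k-Q|\le1/k$ on $B_4$. Hence $\nu_k=\MA(U_k)$ converges vaguely to $dx$ there. Choose $x_k\in\overline{B_1}$ with $f_k(x_k)\le1/k$, and define
\[
 \Phi_k(y)=\max_{x\in\overline{B_4}}\{x\cdot y-U_k(x)-f_k(x)\}.
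\]
These functions are convex and $4$-Lipschitz, with $\Phi_k\le Q+1/k$ and $\Phi_k(x_k)\ge Q(x_k)-2/k$. A subsequence converges locally uniformly to a convex function $\Phi\le Q$ that touches $Q$ at a point of $\overline{B_1}$.

For a compact set $P\subset B_{5/4}$, let $Z_k(P)$ be the compact set of maximizers associated with the points $y\in P$. Such a maximizer $x$ satisfies, for large $k$,
\[
 \tfrac12|x-y|^2+f_k(x)\le\tfrac12|x_k-y|^2+3/k<3.
\]
Thus $Z_k(P)\subset B_{15/4}\cap\{f_k\le3\}$. At $x$ we have $\nabla(U_k+f_k)=y$ and $D^2(U_k+f_k)\ge0$. The arithmetic--geometric mean inequality gives $\det D^2(U_k+f_k)\le\det D^2U_k$ there. By the area formula,
\begin{equation}\label{eq:ABP}
 |P|\le\nu_k(Z_k(P)).
\end{equation}

Since $Z_k(P)\subset\partial\Phi_k(P)$, the sets $Z_k(P)$ eventually lie in any given neighborhood of the compact set $\partial\Phi(P)$. Hence~\eqref{eq:ABP} gives $|P|\le|\partial\Phi(P)|$, that is, $\MA(\Phi)\ge dx$ in $B_{5/4}$. It follows that $\det D^2\Phi\ge1$, and therefore $\Delta\Phi\ge n$, in the viscosity sense. The subharmonic function $\Phi-Q$ attains its maximum at an interior point, so $\Phi=Q$ in $B_{5/4}$.

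Take $P=\overline{B_r}$ with $\frac12<r^n<1$. Then $\partial\Phi(P)=P$, so $Z_k(P)\subset B_1$ for large $k$. Since $\nu_k(B_1)\to|B_1|$, inequality~\eqref{eq:ABP} contradicts the choice of $U_k,f_k$.
\end{proof}

We now decrease $\gamma$, if necessary, so that one exponent serves in Proposition~\ref{prop:flat} and in the next statement.

\begin{proposition}\label{prop:harmonic}
Let $U,V$ be entire convex functions with $\MA(U)=\MA(V)$. Suppose that $[U-Q]_4\le\eta$ and $[V-Q]_4\le\eta$, where $0<\eta<1$. Then there is a harmonic function $g$ on $B_1$ such that
\[
 \sup_{B_1}|U-V-g|\le C\eta^\gamma\,[U-V]_4.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:smooth} and the compactness of bounded families of harmonic functions, it suffices to treat smooth uniformly convex $U,V$ on $\overline{B_4}$. We may assume $[U-V]_4>0$. After adding an affine function to $V$, the function $w=(U-V)/[U-V]_4$ satisfies $|w|\le1$ on $B_4$.

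\emph{Step 1: oscillation.} Since the determinants agree, the arithmetic--geometric mean inequality gives
\[
 \tr\bigl((D^2U)^{-1}D^2w\bigr)\le0\le\tr\bigl((D^2V)^{-1}D^2w\bigr).
\]
Suppose first that $\eta\le\eta_1$, and put $f=8(w-\inf_{B_4}w)/\osc_{B_4}w$. The sets $\{f\le3\}$ and $\{8-f\le3\}$ are disjoint, and $\MA(U)=\MA(V)$. So the conclusion of Lemma~\ref{lem:lowpoint} cannot hold for both $(U,f)$ and $(V,8-f)$. One of $f$ and $8-f$ therefore exceeds $\eta_1$ on $B_1$, which gives
\[
 \osc_{B_1}w\le(1-\eta_1/8)\osc_{B_4}w.
\]
The same argument applies to $r^{-2}U(x+r\,\cdot)$ and $r^{-2}V(x+r\,\cdot)$ whenever $x\in B_3$ and $\sqrt{\eta/\eta_1}\le r\le\frac14$. By iteration, there is $\alpha=\alpha(n)\in(0,1)$ such that
\begin{equation}\label{eq:holder}
 \sup_{B_3}|w-w*\rho_s|\le Cs^\alpha\qquad(\sqrt\eta\le s\le1).
\end{equation}
For $\eta>\eta_1$, this bound is trivial.

\emph{Step 2: the coefficients.} Let $a,b$ be smooth and convex with $[a]_4+[b]_4\le C$. The matrix
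\[
 \mathcal C_{a,b}=\int_0^1\cof D^2\bigl(ta+(1-t)b\bigr)\,dt
\]
is nonnegative and divergence free. We have $\int_{B_3}\tr\mathcal C_{a,b}\le C$, because $\tr\cof M\le\det(I+M)$ for $M\ge0$ and the gradients of $a$ and $b$ have bounded oscillation on $B_3$. For $\chi\in C_c^\infty(B_3)$,
\begin{equation}\label{eq:secant}
 \int\chi\,(\det D^2a-\det D^2b)\,dx=\int(a-b)\,\mathcal C_{a,b}:D^2\chi\,dx.
\end{equation}
This quantity is at most $C[a-b]_4\|\chi\|_{C^2}$ in absolute value. Let $e$ be a unit vector. Apply this bound to the pair $(tU+(1-t)V,\,Q)$, and again after adding $\frac12(e\cdot x)^2$ to both members. Since $e\cdot(\cof M)e=\det(M+e\otimes e)-\det M$, subtraction and integration in $t$ give
\begin{equation}\label{eq:cofactor}
 \left|\int\chi\,(\mathcal C_{U,V}-I)\,dx\right|\le C\eta\|\chi\|_{C^2}.
\end{equation}

\emph{Step 3: approximation.} Let $\phi\in C_c^\infty(B_2)$. By~\eqref{eq:secant},
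\[
 \int w\,\Delta\phi\,dx=\int w\,(I-\mathcal C_{U,V}):D^2\phi\,dx.
\]
On the right, split $w=(w-w*\rho_s)+w*\rho_s$ with $s=\eta^{1/3}$. Use~\eqref{eq:holder} for the first part and~\eqref{eq:cofactor} for the second. This gives
\[
 \left|\int w\,\Delta\phi\,dx\right|\le C(s^\alpha+\eta s^{-2})\|\phi\|_{C^4}\le C\eta^{\alpha/3}\|\phi\|_{C^4}.
\]
Take $\phi=\rho_\sigma(x-\cdot)$ with $x\in B_1$ and $\sigma=\eta^{\alpha/(6n+24)}$. Then $|\Delta(w*\rho_\sigma)|\le C\eta^{\alpha/6}$ in $B_1$. By the maximum principle and~\eqref{eq:holder}, the harmonic function in $B_1$ with boundary values $w*\rho_\sigma$ differs from $w$ by at most $C(\eta^{\alpha/6}+\sigma^\alpha)$.
\end{proof}

\begin{corollary}\label{cor:limit}
Let $U_k,V_k$ be entire convex functions with $\MA(U_k)=\MA(V_k)$, both converging to $Q$ modulo affine functions. Let $a_k>0$ and $W_k=(U_k-V_k)/a_k$. If $\limsup_k[W_k]_r\le Cr^{5/2}$ for all $r\ge1$, then a subsequence of $W_k$ converges, modulo affine functions, to a harmonic quadratic form.
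\end{corollary}

\begin{proof}
Subtract affine functions so that $W_k$ is bounded on $B_1$, and hence on every ball. By the rescaled Proposition~\ref{prop:harmonic}, a subsequence converges locally uniformly to an entire harmonic function $W$. Since $[W]_r\le Cr^{5/2}$, interior estimates give $D^3W=0$.
\end{proof}

\section{Rigidity and proofs of the classification theorems}\label{sec:rigidity}

For entire solutions, the growth assumption in Corollary~\ref{cor:limit} can be removed.

\begin{proposition}\label{prop:rigidity}
Let $\delta_{\mu_k}(1)\to0$, and let $u_k,v_k$ be distinct elements of $\Sol(\mu_k)$ with $[u_k-Q]_1+[v_k-Q]_1\to0$. Then $[u_k-v_k]_1>0$ for large $k$. A subsequence of $(u_k-v_k)/[u_k-v_k]_1$ converges, modulo affine functions, to a harmonic quadratic form $q$ with $[q]_1=1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:flat}, $[u_k-Q]_r\to0$ for every $r$. Put $T_{k,0}=I$. Lemma~\ref{lem:balance} gives $T_{k,1}\to2I$ such that $u_k$ is balanced on $T_{k,1}B_1$. Lemma~\ref{lem:chain}(b) with $s=2$ continues this to a sequence $T_{k,j}$. For large $k$, the ellipsoids $T_{k,j}B_1$ increase to $\R^n$. As $k\to\infty$,
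\begin{equation}\label{eq:chain}
 \sup_j\|T_{k,j}^{-1}T_{k,j+1}-2I\|\to0,\qquad
 \sup_j\,[\Rs_{T_{k,j}}u_k-Q]_r\to0\quad\text{for each }r.
\end{equation}

Set $a_{k,j}=[\Rs_{T_{k,j}}(u_k-v_k)]_1$. Let $J_k$ be the first index with $a_{k,j}\ge1$, or $J_k=\infty$ if there is none. For large $k$ we have $J_k\ge1$. If $J_k$ is finite, then~\eqref{eq:growth}, applied to $v_k$ at the index $J_k-1$, gives $a_{k,J_k}\le C$. Thus the numbers $a_{k,j}$ with $j\le J_k$ are bounded by $C$, and they are not all zero. Choose $j_k\le J_k$ to maximize $2^{-j/2}a_{k,j}$ in this range, and put
\[
 a_k=a_{k,j_k}>0,\qquad U_k=\Rs_{T_{k,j_k}}u_k,\qquad V_k=\Rs_{T_{k,j_k}}v_k,\qquad W_k=\frac{U_k-V_k}{a_k}.
\]
From any subsequence we can extract another along which $a_k\to a\ge0$. We claim that, after a further extraction, $W_k$ converges modulo affine functions to a quadratic form $q$. Necessarily $[q]_1=1$.

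If $a>0$, Proposition~\ref{prop:flat} shows that a subsequence of $V_k$ converges to some $Q_A$, and we take $q=(Q-Q_A)/a$. If $a=0$, then $J_k-j_k\to\infty$, because $2^{-J_k/2}\le2^{-j_k/2}a_k$. For each fixed $i\ge0$ and large $k$, maximality gives $a_{k,j_k+i}\le2^{i/2}a_k$. By~\eqref{eq:chain}, $\limsup_k[W_k]_r\le Cr^{5/2}$ for $r\ge1$. In particular $V_k\to Q$, so Corollary~\ref{cor:limit} applies. In this case $q$ is harmonic.

If $j_k\ge1$ along the subsequence, then~\eqref{eq:chain} and the homogeneity of $q$ give $a_{k,j_k-1}/a_k\to[q]_1=1$. But maximality bounds this ratio by $2^{-1/2}$. Hence $j_k=0$ for all large $k$. Then $a_k=[u_k-v_k]_1\to0$, and the case $a=0$ gives the assertion.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:main}]
We take $\delta_0\le\delta_2$. Part (ii) is then Lemma~\ref{lem:chain}(a). For (i), we may assume that $E=B_1$ and $\delta_\mu(1)\le\delta_0$.

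\emph{Uniqueness.} If no $\delta_0$ works, there are measures with $\delta_{\mu_k}(1)\to0$ and distinct $u_k,v_k\in\Sol(\mu_k)$ that are balanced on $B_1$. By Proposition~\ref{prop:flat}, they satisfy the hypotheses of Proposition~\ref{prop:rigidity}. The resulting harmonic form has $D^2q=H(q)^\circ=0$, which contradicts $[q]_1=1$.

\emph{Existence.} Fix $R\ge3$. For $A\in\A$, put $h_A=\frac12R^2\|A\|$. The ellipsoid $\Omega_A=\{Q_A<h_A\}$ has inradius $R$. For $0\le s\le1$, the measure $\mu_s=(1-s)\,dx+s\mu$ satisfies $\delta_{\mu_s}(1)\le\delta_0$. Let $u_{A,s}$ solve
\[
 \MA(u_{A,s})=\mu_s\ \text{ in }\Omega_A,\qquad u_{A,s}=h_A\ \text{ on }\partial\Omega_A.
\]
By (M4), the map $F_s(A)=H(u_{A,s})^\circ$ is continuous in $(s,A)$, and $F_0(A)=A^\circ$.

Let $\tilde u$ be $u_{A,s}$ minus a supporting function at the origin. Rescale $\Omega_A$ to $B_1$ and apply Lemma~\ref{lem:homog} and~\eqref{eq:gradient}. For small $\delta_0$, this gives $|\tilde u-Q_A|\le h_A/8$ in $\Omega_A$. Hence Lemma~\ref{lem:sections} applies to $\tilde u$ with $h=h_A/4$. If $F_s(A)=0$, its parts (b) and (c) give $m\le C$ and
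\begin{equation}\label{eq:apriori}
 B_{ct^c}\subset\{\tilde u<t\}\subset\Omega_A\qquad(m\le t\le h_A/4).
\end{equation}
Taking $t=h_A/4$ gives $\|A\|\le CR^C$. So the zeros of the maps $F_s$ stay in one compact subset of $\A$. Since $F_0$ is a diffeomorphism onto the traceless matrices, homotopy invariance of the degree provides a zero of $F_1$.

Now let $R\to\infty$. Since $h_A\ge R^2/2$, the corresponding functions $\tilde u$ are locally uniformly bounded by~\eqref{eq:apriori}. A subsequence converges to an entire solution that is balanced on $B_1$.

\emph{Topology.} We return to the original coordinates. For $R>R_0$, let $\A_R=\{A\in\A:\|A\|<R^2/R_0^2\}$. The matrix logarithm maps $\A_R$ onto a nonempty open convex set of traceless symmetric matrices. So $\A_R$ is homeomorphic to $\R^N$, where $N=n(n+1)/2-1$. For $A\in\A_R$, let $\Psi_R(A)$ be the solution balanced on $RA^{-1/2}B_1$, and put $\Sol_R=\Psi_R(\A_R)$.

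If $A_i\to A$ in $\A_R$, then $\Psi_R(A_i)$ is precompact by Lemma~\ref{lem:sections}, and every limit equals $\Psi_R(A)$ by uniqueness. Thus $\Psi_R$ is continuous. It is injective by Lemma~\ref{lem:chain}(c). Next suppose that $u_i\to\Psi_R(A)$ in $\Sol(\mu)$, and let $T=RA^{-1/2}$. For small $\delta_0$ and large $i$, Lemma~\ref{lem:balance} applies to $\Rs_Tu_i$, and $H(\Rs_Tu_i)^\circ\to0$. Hence $u_i=\Psi_R(A_i)$ for large $i$, with $A_i\to A$. Therefore $\Sol_R$ is open and $\Psi_R$ is a homeomorphism onto it.

By Lemma~\ref{lem:chain}(a) and (b), the sets $\Sol_{2^jR_0}$, $j\ge1$, increase and cover $\Sol(\mu)$. Brown's theorem~\cite{Brown} states that a space covered by an increasing sequence of open subsets, each homeomorphic to $\R^N$, is itself homeomorphic to $\R^N$. This proves (iii).
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:rate}]
Choose $p$ so that $(p\gamma-1)\gamma\ge2$, and choose $R_0\ge2$ with $\delta_\mu(R_0)\le\delta_0$. We keep the notation of the preceding proof. On $\A$ we use the complete metric $d(A,A')=|\log(A^{-1/2}A'A^{-1/2})|$.

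\emph{Asymptotics.} For $u\in\Sol_R$, put $A_j(u)=\Psi_{2^jR}^{-1}(u)$. Let $\lambda=R\|A_0(u)\|^{-1/2}>R_0$ be the inradius of the first ellipsoid. By Lemma~\ref{lem:chain}(b) and (c), the $j$th ellipsoid has inradius at least $(3/2)^j\lambda$, and
\[
 d(A_j,A_{j+1})\le C\delta_\mu\bigl((3/2)^j\lambda\bigr)^\gamma\le C_\mu(j+\log\lambda)^{-p\gamma}.
\]
So $A_j$ converges uniformly on $\Sol_R$ to a continuous map $A_\infty$, with
\begin{equation}\label{eq:shape}
 d(A_j,A_\infty)\le C_\mu(j+\log\lambda)^{1-p\gamma}.
\end{equation}
Combining this with Proposition~\ref{prop:flat} on the $j$th ellipsoid gives
\begin{equation}\label{eq:rate}
 [\Rs_ru-Q_{A_\infty(u)}]_4=O\bigl((\log r)^{1-p\gamma}\bigr)\qquad(r\to\infty).
\end{equation}
This proves~\eqref{eq:asymptotic}. It also shows that $A_\infty$ does not depend on $R$, so it is a continuous map on all of $\Sol(\mu)$.

\emph{Surjectivity.} By~\eqref{eq:shape} with $j=0$, the continuous maps $A_\infty\circ\Psi_R$ converge to the identity as $R\to\infty$, uniformly on compact subsets of $\A$. By Brouwer's fixed point theorem, any given $A\in\A$ lies in their image for large $R$.

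\emph{Injectivity.} Suppose that distinct $u,v\in\Sol(\mu)$ have the same matrix $A_\infty$. A linear change of variables preserves the hypothesis on $\mu$, so we may assume that this matrix is $I$. Put $w=u-v$. Proposition~\ref{prop:rigidity} applies to $\Rs_ru$ and $\Rs_rv$ along every sequence $r\to\infty$. Hence, for all large $r$,
\[
 0<[\Rs_{2r}w]_4\le C|H(\Rs_rw)|.
\]
By~\eqref{eq:rate} and Proposition~\ref{prop:harmonic}, the function $\Rs_{2r}w$ differs on $B_1$ from a harmonic function $g$ by $O((\log r)^{-2})[\Rs_{2r}w]_4$. Since $H(g)=H(\Rs_{1/2}g)$, we obtain
\[
 |H(\Rs_{2r}w)-H(\Rs_rw)|\le O\bigl((\log r)^{-2}\bigr)\,|H(\Rs_rw)|.
\]
These relative errors are summable along $r=2^j$. Hence $|H(\Rs_{2^j}w)|$ is bounded away from zero for large $j$, which contradicts $w=o(|x|^2)$.

Thus $A_\infty$ is a continuous bijection between two spaces homeomorphic to $\R^N$. By invariance of domain, it is a homeomorphism.
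\end{proof}

\section{Stationary solutions}\label{sec:stationary}

In this section there is no hypothesis on $\delta_\mu$. The main step is to exclude segments of solutions. The energy below is a real analogue of the mixed energies in~\cite{HuTu}. The device of exchanging one Hessian for the identity by integration by parts is familiar from B\l ocki's uniqueness argument~\cite{Blocki}.

\begin{lemma}\label{lem:segment}
Let $u,v$ be entire convex functions, both equal to $Q+o(|x|^2)$. If $\MA((1-t)u+tv)$ is independent of $t\in[0,1]$, then $u-v$ is affine.
\end{lemma}

\begin{proof}
Suppose not. The numbers $a_j=[\Rs_{2^j}(u-v)]_1$ are eventually positive and tend to zero. Choose $j_k\to\infty$ with $a_{j_k}=\max_{j\ge j_k}a_j$, and set
\[
 z_k=\tfrac12\Rs_{2^{j_k}}(u+v),\qquad W_k=a_{j_k}^{-1}\Rs_{2^{j_k}}(u-v).
\]
Then $[W_k]_1=1$ and $[W_k]_r\le4r^2$ for $r\ge1$. By Corollary~\ref{cor:limit}, after subtracting affine functions and passing to a subsequence, $W_k$ converges locally uniformly to a harmonic quadratic form $q\ne0$, and $|W_k|\le C(1+|x|^2)$. By convexity, $|\nabla W_k|\le C_k(1+|x|)$. By the hypothesis and~\eqref{eq:gradient}, there are positive $\sigma_k\to0$ such that
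\[
 |z_k-Q|\le\sigma_k(1+|x|^2),\qquad |\nabla(z_k-Q)|\le\sigma_k(1+|x|).
\]

Fix $k$, and put $z=z_k*\rho_\varepsilon$, $W=W_k*\rho_\varepsilon$ and $g=W-q$. For symmetric matrices $M,M'$, let $\langle M,M'\rangle$ be the mixed discriminant of $M$, $M'$ and $n-2$ copies of $D^2z$. It is nonnegative when $M,M'\ge0$, and
\begin{equation}\label{eq:mixed-mass}
 \int_{B_r}\bigl(\langle I,I\rangle+\langle I,D^2z\rangle\bigr)\le C\int_{B_r}\det(I+D^2z)\le Cr^n\qquad(r\ge1).
\end{equation}
Mixed cofactor matrices of Hessians are divergence free. So for smooth $a,b$ and $\zeta\in C_c^\infty$,
\begin{equation}\label{eq:parts}
 \int\zeta\,\langle D^2a,D^2b\rangle=-\int\langle\nabla\zeta\odot\nabla a,D^2b\rangle=-\int\langle\nabla a\odot\nabla b,D^2\zeta\rangle,
\end{equation}
where $\odot$ is the symmetrized tensor product.

For $|t|\le a_{j_k}/2$, the measure $\det D^2(z+tW)\,dx$ converges as $\varepsilon\to0$ to a limit independent of $t$. Consider the coefficients of $t$ and $t^2$. By polynomial interpolation, $\langle D^2W,D^2z\rangle$ and $\langle D^2W,D^2W\rangle$ are locally bounded in $L^1$ and converge vaguely to zero. Their integrals against uniformly convergent continuous functions with a common compact support are therefore $o(1)$ as $\varepsilon\to0$.

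For $r\ge1$, define
\[
 \mathcal E_k(r)=\limsup_{\varepsilon\to0}\ r^{-n-2}\int_{B_r}\langle\nabla g\otimes\nabla g,I\rangle.
\]
For each $k$, this is bounded in $r$, by~\eqref{eq:mixed-mass} and the gradient bound for $W_k$. We claim that
\begin{equation}\label{eq:energy}
 \mathcal E_k(r)\le Cr^{-2}\sup_{B_{2r}}|W_k-q|+C\sigma_k\bigl(1+\mathcal E_k(2r)\bigr).
\end{equation}
All the bounds above are preserved by $\Rs_r$, so it suffices to take $r=1$. Let $\chi\in C_c^\infty(B_2)$ be nonnegative and equal to one on $B_1$, and put $\zeta=\chi(Q-z)$. For small $\varepsilon$,
\begin{equation}\label{eq:zeta}
 |\zeta|+|\nabla\zeta|+|\chi I-\chi D^2z-D^2\zeta|\le C\sigma_k\mathbf 1_{B_2}.
\end{equation}
Since $D^2g=D^2W-D^2q$ and $|g|\le C$ on $B_2$, integration by parts gives
\[
 \int\chi\langle\nabla g\otimes\nabla g,D^2z\rangle
 =\frac12\int g^2\langle D^2\chi,D^2z\rangle+\int\chi g\langle D^2q,D^2z\rangle+o(1)
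 \le C\sup_{B_2}|g|+o(1).
\]
Similarly, \eqref{eq:parts} and the Cauchy--Schwarz inequality give
\begin{align*}
 \int\langle\nabla g\otimes\nabla g,D^2\zeta\rangle
 &=-\int\zeta\langle D^2g,D^2g\rangle\\
 &=\int\zeta\langle D^2q,D^2q\rangle-2\int\langle\nabla\zeta\odot\nabla g,D^2q\rangle+o(1)\\
 &\le C\sigma_k\bigl(1+\mathcal E_k(2)^{1/2}\bigr)+o(1).
\end{align*}
In the last step we wrote $D^2q$ as a difference of nonnegative matrices. Together with~\eqref{eq:zeta}, these two bounds prove~\eqref{eq:energy}.

For large $k$, taking the supremum over $r$ in~\eqref{eq:energy} gives $\sup_r\mathcal E_k(r)\le C$. Using~\eqref{eq:energy} once more, we get $\mathcal E_k(2)\to0$. Expanding $\langle D^2W,D^2W\rangle$ and applying~\eqref{eq:parts} now yields
\[
 \limsup_{\varepsilon\to0}\left|\int\chi\langle D^2q,D^2q\rangle\right|
 \le C\bigl(\mathcal E_k(2)^{1/2}+\mathcal E_k(2)\bigr)\longrightarrow0\qquad(k\to\infty).
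\]
On the other hand, $z_k\to Q$. By (M1) and polarization, as $\varepsilon\to0$ and then $k\to\infty$, the same integral tends to
\[
 \frac{(\Delta q)^2-|D^2q|^2}{n(n-1)}\int\chi\,dx.
\]
This number is negative because $q\ne0$ is harmonic, a contradiction.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:stationary}]
By a linear change of variables, we may assume $A=I$.

\emph{Asymptotics.} Let $u$ be a stationary solution with $\EE D^2u\le I\,dx$. By the multiparameter ergodic theorem, almost surely $\Rs_r\mu\to dx$ and $D^2\Rs_ru\to\bar A\,dx$ vaguely. Here $\bar A\ge0$ is a random matrix with $(\EE\bar A)\,dx=\EE D^2u$. By~\eqref{eq:trace}, the family $\Rs_ru$ is precompact modulo affine functions, so it converges to $\frac12x\cdot\bar Ax$. Then (M1) gives $\det\bar A=1$, while $\EE\tr\bar A\le n$. The arithmetic--geometric mean inequality forces $\bar A=I$. Hence $u=Q+o(|x|^2)$ almost surely, and $\EE D^2u=I\,dx$.

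\emph{Uniqueness.} Take two such solutions $u,v$, coupled to be conditionally independent given $\mu$. The law of $(\mu,u,v)$ is translation invariant. By Lemma~\ref{lem:smooth}, $\nu_t=\MA((1-t)u+tv)-\mu$ is a nonnegative stationary random measure. By (M1) and the preceding paragraph, $\Rs_r\nu_t\to0$. The ergodic theorem, applied to $x\mapsto\min\{1,\nu_t(B_1(x))\}$, shows that $\nu_t=0$ almost surely. This holds simultaneously for all rational $t\in[0,1]$, and hence for all $t$. By Lemma~\ref{lem:segment}, $u=v$ in $\Sol(\mu)$. So the conditional laws of $u$ and $v$ given $\mu$ are one and the same point mass, located at a measurable function $F(\mu)$.

\emph{Existence and convergence.} The uniform shift $\xi$ makes the law of $(\mu_L,u_L)$ translation invariant; for a Poisson process this holds without the shift. Since $u_L-Q$ is periodic, $\EE D^2u_L=I\,dx$. By~\eqref{eq:trace}, $\EE[u_L]_r\le Cr^2$, so the laws of $u_L$ modulo affine functions are tight. Also $\mu_L\to\mu$ vaguely in probability. By (M1) and Fatou's lemma, every subsequential limit in law of $(\mu_L,u_L)$ is a stationary solution with $\EE D^2u\le I\,dx$. This proves existence, and shows that $(\mu,u_L)$ converges in law to $(\mu,F(\mu))$. The first marginal is fixed, so Lusin's theorem allows us to apply $F$ to it. Thus $(F(\mu),u_L)$ converges in law to $(F(\mu),F(\mu))$, which means that $u_L\to F(\mu)$ in probability.
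\end{proof}

\appendix
\section{The discrepancy of the Poisson process}\label{app:poisson}

We prove that $\delta_\mu(R)=O(R^{-1/4})$ almost surely.

Let $T$ be an integer matrix with $TB_1\supset B_1$, and put $V=|\det T|$. Then $\|T\|\le V$, so at most $(2V+1)^{n^2}$ such matrices have a given value of $V$. Let $k=\lceil V^{1/(4n)}\rceil$, and divide $[-1,1)^n$ into $(2k)^n$ cubes of side $1/k$. The image $P$ of each cube under $T$ has volume at least $cV^{3/4}$. Chernoff's bound gives
\[
 \mathbb P\left(\left|\frac{\mu(P)}{|P|}-1\right|>\frac1k\right)\le2\exp(-c|P|/k^2)\le2\exp(-cV^{1/2}).
\]
These probabilities are summable over all $T$ and $P$. By the Borel--Cantelli lemma, almost surely none of these events occurs once $V$ is large. Approximating a test function by a constant on each cube then gives $\disc(\mu,TB_1)\le C/k\le CV^{-1/(4n)}$.

Now let $E=T_0B_1\supset B_R$ be arbitrary, with $R\ge n$. Round the entries of $2T_0$ to obtain an integer matrix $T$. Then $\|T_0^{-1}T-2I\|\le\frac12$, so $E\subset TB_1\subset3E$ and $|\det T|\ge R^n$. One third of a test function for $E$ is a test function for $TB_1$. Therefore, for all large $R$,
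\[
 \disc(\mu,E)\le3^{n+1}\disc(\mu,TB_1)\le CR^{-1/4}.
\]

\begin{thebibliography}{99}\small

\bibitem{AKT} M.~Ajtai, J.~Koml\'os, and G.~Tusn\'ady, On optimal matchings, \emph{Combinatorica} \textbf{4} (1984), 259--264.

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} \textbf{40} (1987), 803--847.

\bibitem{BLZ} J.~Bao, H.~Li, and L.~Zhang, Monge--Amp\`ere equation on exterior domains, \emph{Calc. Var. Partial Differential Equations} \textbf{52} (2015), 39--63.

\bibitem{Blocki} Z.~B\l ocki, Uniqueness and stability for the complex Monge--Amp\`ere equation on compact K\"ahler manifolds, \emph{Indiana Univ. Math. J.} \textbf{52} (2003), 1697--1701.

\bibitem{Brown} M.~Brown, The monotone union of open $n$-cells is an open $n$-cell, \emph{Proc. Amer. Math. Soc.} \textbf{12} (1961), 812--814.

\bibitem{CG} L.~A.~Caffarelli and C.~E.~Guti\'errez, Properties of the solutions of the linearized Monge--Amp\`ere equation, \emph{Amer. J. Math.} \textbf{119} (1997), 423--465.

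\bibitem{CL2003} L.~A.~Caffarelli and Y.~Y.~Li, An extension to a theorem of J\"orgens, Calabi, and Pogorelov, \emph{Comm. Pure Appl. Math.} \textbf{56} (2003), 549--583.

\bibitem{CL2004} L.~A.~Caffarelli and Y.~Y.~Li, A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} \textbf{21} (2004), 97--120.

\bibitem{CNS} L.~A.~Caffarelli, L.~Nirenberg, and J.~Spruck, The Dirichlet problem for nonlinear second-order elliptic equations. I. Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} \textbf{37} (1984), 369--402.

\bibitem{Calabi} E.~Calabi, Improper affine hyperspheres of convex type and a generalization of a theorem by K.~J\"orgens, \emph{Michigan Math. J.} \textbf{5} (1958), 105--126.

\bibitem{ChouWang} K.-S.~Chou and X.-J.~Wang, Entire solutions of the Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} \textbf{49} (1996), 529--539.

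\bibitem{Cordero} D.~Cordero-Erausquin, Sur le transport de mesures p\'eriodiques, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{329} (1999), 199--202.

\bibitem{CGLWZ} G.~Cui, C.~Gu, N.~Q.~Le, L.~Wang, and B.~Zhou, Global H\"older estimates for linearized Monge--Amp\`ere equations in divergence form with applications to dual semigeostrophic equations and periodic homogenization, preprint, 2026, arXiv:2610.02071.

\bibitem{Figalli} A.~Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem{GHO18} M.~Goldman, M.~Huesmann, and F.~Otto, A large-scale regularity theory for the Monge--Amp\`ere equation with rough data and application to the optimal matching problem, preprint, 2018, arXiv:1808.09250.

\bibitem{GHO21} M.~Goldman, M.~Huesmann, and F.~Otto, Quantitative linearization results for the Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} \textbf{74} (2021), 2483--2560.

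\bibitem{Gutierrez} C.~E.~Guti\'errez, \emph{The Monge--Amp\`ere Equation}, second edition, Birkh\"auser, 2016.

\bibitem{HuTu} J.~Hu and X.~Tu, A Liouville theorem for plurisubharmonic functions with periodic complex Monge--Amp\`ere measure, preprint, 2026, arXiv:2610.40004.

\bibitem{Huesmann} M.~Huesmann, Optimal transport between random measures, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{52} (2016), 196--232.

\bibitem{HS} M.~Huesmann and K.-T.~Sturm, Optimal transport from Lebesgue to Poisson, \emph{Ann. Probab.} \textbf{41} (2013), 2426--2478.

\bibitem{JianWang} H.~Jian and X.-J.~Wang, Existence of entire solutions to the Monge--Amp\`ere equation, \emph{Amer. J. Math.} \textbf{136} (2014), 1093--1106.

\bibitem{JLT} T.~Jin, Y.~Y.~Li, H.~V.~Tran, and X.~Tu, A Liouville theorem for convex functions with periodic Monge--Amp\`ere measure, preprint, arXiv:2511.15021.

\bibitem{JLT2} T.~Jin, Y.~Y.~Li, H.~V.~Tran, and X.~Tu, Optimal convergence rates in homogenization of Monge--Amp\`ere equations with periodic measures, preprint, 2026, arXiv:2610.03269.

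\bibitem{Jorgens} K.~J\"orgens, \"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$, \emph{Math. Ann.} \textbf{127} (1954), 130--134.

\bibitem{LiLu} Y.~Y.~Li and S.~Lu, Monge--Amp\`ere equation with bounded periodic data, \emph{Anal. Theory Appl.} \textbf{38} (2022), 128--147.

\bibitem{Pogorelov} A.~V.~Pogorelov, On the improper convex affine hyperspheres, \emph{Geom. Dedicata} \textbf{1} (1972), 33--46.

\bibitem{Simon} L.~Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math. (2)} \textbf{118} (1983), 525--571.

\bibitem{TZ} E.~V.~Teixeira and L.~Zhang, Global Monge--Amp\`ere equation with asymptotically periodic data, \emph{Indiana Univ. Math. J.} \textbf{65} (2016), 399--422.

\end{thebibliography}
\end{document}
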